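# The amoeba law for non-Hermitian Toeplitz matrices with vanishing on-site disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limiting eigenvalue distribution of a banded multilevel Toeplitz matrix perturbed by a vanishing random diagonal matrix. In every dimension and for every Lipschitz shape, its logarithmic potential is the minimum of the Ronkin function of the symbol. This proves the amoeba formula of Wang, Song and Wang for the density of states, in the weak-disorder form conjectured by Xiong, Xing and Hu. For scalar symbols the noise may be as small as $e^{-o(L)}$, where $L$ is the linear size, and this range is optimal. For slowly varying coefficients we obtain a variational formula. It reduces to the Kuijlaars–Román average of frozen Toeplitz laws in dimension one, but not in dimension two.

## 1. The problem and the results

### Setting

Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain and $\Lambda=L\Omega\cap\mathbb Z^d$. We use the maximum norm on $\mathbb R^d$. Consider a symbol
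$$a(x,z)=\sum_{k\in\mathbb Z^d,\ |k|\le r}a_k(x)z^k$$
with continuous coefficients $a_k:\overline\Omega\to\mathbb C^{n\times n}$, and the matrix
$$H_L=\big(a_{y-x}(x/L)\big)_{x,y\in\Lambda}\qquad\text{of size } N=n|\Lambda|.$$

Let $V$ be diagonal, with $N$ independent entries distributed as a random variable $\xi$. We assume that for some $\kappa\in(0,1]$,
$$\mathbb E|\xi|^\kappa+\sup_{w\in\mathbb C}\mathbb E|\xi-w|^{-\kappa}<\infty. \tag{1}$$
Real or complex uniform and Gaussian variables qualify. Throughout,
$$\delta=\delta_L\to0,\qquad t=\log(1/\delta),$$
and $\nu_L$ is the normalized eigenvalue counting measure of $H_L+\delta V$.

Define the Ronkin function and a potential by
$$R_E(x,p)=\int_{[0,2\pi]^d}\log\big|\det\big(a(x,e^{p+i\theta})-E\big)\big|\frac{d\theta}{(2\pi)^d},\qquad p\in\mathbb R^d,$$
$$\Phi(E)=\inf_{u\in C^1(\mathbb R^d)}\frac1{n|\Omega|}\int_\Omega R_E(x,\nabla u(x))\,dx. \tag{2}$$
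For constant coefficients, $\Phi(E)=\frac1n\inf_pR_E(p)$. We write $\nu_L\to\nu$ to mean that $\Phi$ is locally integrable, $\nu=\frac1{2\pi}\Delta\Phi$ is a probability measure, and $\nu_L$ converges to $\nu$ weakly in probability.

### Previous work

For $d=1$ and constant coefficients, the unperturbed limit was found by Schmidt–Spitzer and Hirschman; see [BG]. Kuijlaars and Román [KR, Theorem 1.2] treated slowly varying Hessenberg band matrices by freezing the coefficients and integrating the frozen Toeplitz laws. They assumed real interlacing eigenvalues and real frozen spectra. Without such hypotheses the averaged law can fail [Sh].

Giandinoto and Shapiro [GS, Conjecture 4.1] conjectured that vanishing noise inside the band restores the averaged law. They state this as a theorem for tridiagonal matrices; their argument identifies the potential off the union of the frozen spectra. By [Sh], some lower bound on the noise is necessary.

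For $d\ge2$ and constant coefficients, Wang, Song and Wang [WSW] proposed $\frac1n\inf_pR_E(p)$ as the universal spectral potential. Szegő's theorem justifies this only at energies where the rescaled symbol is invertible and has no winding. The remaining energies typically fill a region of positive area, which carries the measure. Xiong, Xing and Hu [XXH] found that unperturbed spectra depend on the shape. Their Conjecture 2 asserts that disorder restores the amoeba spectrum when $L\to\infty$ and then $\delta\to0$. To my knowledge, the evidence so far has been numerical and heuristic; see also [GFHW].

A separate body of rigorous work shows that small noise leads to the Weyl law, the push-forward of phase-space volume by the symbol. This holds for dense noise [BPZ, SV] and, in certain settings, for random potentials [Sj, QT]. In general the Weyl law differs from $\nu$.

### New results

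Call a constant symbol *irreducible* if the following directed graph on $\mathbb Z^d\times\{1,\dots,n\}$ is strongly connected: there is an edge $(x,\alpha)\to(x+k,\beta)$ whenever $a_k(\alpha,\beta)\ne0$. The Newton polytope of $\det(a(z)-E)$ is the same for all but finitely many $E$, and it contains $0$. Call the symbol *nondegenerate* if $0$ is an interior point.

**Theorem 1 (amoeba law).** *Let the coefficients be constant. Then $\nu_L\to\nu$ in each of these cases:*

- *(a) $n=1$, the symbol is arbitrary, and $t=o(L)$;*
- *(b) the symbol is irreducible and nondegenerate, and $t=o(L)$;*
- *(c) the symbol is irreducible, and $t=o(\sqrt L)$.*

*For every $c>0$ there is a scalar symbol on the square for which the conclusion fails with $\delta=e^{-cL}$.*

Since $\delta_L$ may tend to zero arbitrarily slowly, a diagonal argument gives the iterated limit of [XXH] for the density of states:
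$$\lim_{\delta\to0}\limsup_{L\to\infty}\mathbb P\big(\operatorname{dist}(\nu_L,\nu)>\varepsilon\big)=0.$$
Here dist is any metric for weak convergence.

**Theorem 2 (variable coefficients).** *Let $n=1$ and let the $a_k$ be Hölder continuous. Let $\mathcal K$ be the set of $k\neq0$ for which $a_k$ has no zero in $\overline\Omega$. Suppose that $\mathcal K$ generates $\mathbb Z^d$ as a semigroup, and that $a_k\equiv0$ for $k$ outside its convex hull. If $t=O(\log L)$, then $\nu_L\to\nu$.*

If $a(x,z)=a(x,z^{-1})$, then $u=0$ is optimal in (2) and we recover the Weyl law. Section 6 gives an example where $\nu$ is not the average of the frozen laws.

**Theorem 3 (dimension one).** *Let $d=n=1$ and $\Omega=(0,1)$, with arbitrary continuous coefficients, and let $t=o(L)$. Then*
$$\nu_L\to\nu=\int_0^1\nu_x\,dx,$$
*where $\nu_x$ is the Schmidt–Spitzer–Hirschman measure of $a(x,\cdot)$. The same holds for $H_L+D+\delta X+\delta V$, where $D$ and $X$ have bandwidth $r$, $D$ is deterministic with $\|D\|\to0$, and $X$ is independent of $V$ with uniformly bounded $\kappa$-th moments of its entries.*

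This proves the conjecture of [GS] for noise satisfying (1) and $t=o(L)$.

We do not treat atomic noise, disorder confined to the boundary, unperturbed generic shapes, or convergence of spectra as sets.

### Method

As in [KR], we freeze the coefficients, compute the potential of the frozen Toeplitz problem, and integrate over position. Interlacing is no longer available. Instead we use real stability, the multivariate form of real-rootedness, of an auxiliary polynomial. This compares the random determinant with a convex minimization over diagonal similarities. Freezing can be justified in that convex problem.

Constants $C$ may depend on $a$, $\Omega$, $E$ and the noise laws, but not on $L$. We use the following standard facts [PR]. The Ronkin function of a nonzero Laurent polynomial $\sum c_kz^k$ is convex, and
$$\max_{v\text{ vertex of the Newton polytope}}\big(\log|c_v|+v\cdot p\big)\le R(p)\le\log\sum_k|c_k|e^{k\cdot p}. \tag{3}$$

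## 2. Principal minors and diagonal similarities

Let $A$ be any $N\times N$ matrix. Write $A_{S,T}$ for its submatrix with rows $S$ and columns $T$, and $A_S=A_{S,S}$. For $\phi\in\mathbb R^N$ put
$$A^\phi(i,j)=e^{\phi(j)-\phi(i)}A(i,j),\qquad \phi(S)=\sum_{i\in S}\phi(i).$$
Define
$$W_\delta(A)=\sum_S\delta^{|S|}|\det A_{S^c}|,\qquad F_\tau(A,\phi)=\tfrac12\log\det\big(\tau^2+A^\phi(A^\phi)^*\big).$$
By the Cauchy–Binet formula,
$$e^{2F_\tau(A,\phi)}=\sum_{|S|=|T|}\tau^{2|S|}e^{2\phi(S)-2\phi(T)}|\det A_{S^c,T^c}|^2. \tag{4}$$

**Lemma 4.** *For every $A$ and every $\delta>0$,*
$$\inf_\phi F_{\delta^2}(A,\phi)-\tfrac12\delta^2N\le\log W_\delta(A)\le\inf_\phi F_{\sqrt\delta}(A,\phi)+\tfrac12\delta N.$$

The lower bound adapts Gurvits's capacity method [Gu], in the paired-variable form of [AO, StV].

*Proof.* Cauchy–Schwarz gives
$$W_\delta^2\le(1+\delta)^N\sum_S\delta^{|S|}|\det A_{S^c}|^2.$$
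The last sum is the part $S=T$ of (4) with $\tau=\sqrt\delta$. This proves the upper bound.

Call a polynomial *stable* if it is identically zero or has no zero with all variables in the open upper half-plane. Stability is preserved by positive scaling of variables, identification of variables, differentiation, and real specialization [Wa, Lemma 2.4]. Consider
$$q_0(x,y)=\det\big(\delta^4\operatorname{diag}(x)+A\operatorname{diag}(y)A^*\big)=\sum_{|S|=|T|}\delta^{4|S|}|\det A_{S^c,T^c}|^2x^Sy^{T^c}.$$
It is stable, because the matrix has positive definite imaginary part when all variables are in the upper half-plane. Define
$$q_j=(\delta^{-2}\partial_{x_j}+\partial_{y_j})q_{j-1}\big|_{x_j=y_j=0}.$$
This amounts to substituting $(x_j,y_j)=(\delta^{-2}s,s)$ and differentiating at $s=0$. Hence each $q_j$ is stable and multi-affine, with nonnegative coefficients.

Put $c_j=\inf_{s>0}q_j(s,s)/\prod_{i>j}s_i$. Taking $s=e^{2\phi}$ gives $c_0=\inf_\phi e^{2F_{\delta^2}(A,\phi)}$. Only the terms $S=T$ survive all $N$ steps, so
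$$c_N=\sum_S\delta^{2|S|}|\det A_{S^c}|^2\le W_\delta^2.$$
It remains to prove $c_{j-1}\le(1+\delta^2)c_j$.

Fix the other variables at positive values and write $q_{j-1}=\alpha+\beta x_j+\gamma y_j+\eta x_jy_j$. The substitution $(x_j,y_j)=(\delta^{-2}s,\delta^2s)$ gives a real stable polynomial of degree at most two. Therefore $2\sqrt{\alpha\eta}\le\delta^{-2}\beta+\delta^2\gamma$, and
$$\inf_{s>0}\frac{\alpha+(\beta+\gamma)s+\eta s^2}{s}=\beta+\gamma+2\sqrt{\alpha\eta}\le(1+\delta^2)(\delta^{-2}\beta+\gamma)=(1+\delta^2)q_j.\qquad\square$$

From now on $F=F_{\delta^2}$ and $t\ge2$.

**Lemma 5.**

1. *$F(A,\cdot)$ is convex, and $F(A,\phi)\ge\log|\det A|$.*
2. *If $I_1,I_2,\dots$ are disjoint index sets with no nonzero entries of $A$ between different sets, then*
$$F(A,\phi)\ge\sum_jF(A_{I_j},\phi)-2t\Big(N-\sum_j|I_j|\Big).$$
3. *If each row and column of $A$ has at most $b$ nonzero entries, then*
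$$\sum_{i,j}\log^+|A^\phi(i,j)|\le2b^2\big(F(A,\phi)+2tN\big).$$

*Proof.* Part 1 is immediate from (4). For part 2, keep only the terms with $S^c,T^c\subset\bigcup I_j$.

For part 3, say that nonzero entries $(i,j)$ and $(i',j')$ conflict if $A(i,j')\ne0$ or $A(i',j)\neq0$. Each entry conflicts with fewer than $2b^2$ others. So the entries with $|A^\phi(i,j)|\ge1$ split into $2b^2$ conflict-free classes. The rows and columns of one class form a submatrix with exactly one nonzero entry in each row and column. Its term in (4) bounds the sum over that class by $F+2tN$. ∎

## 3. Reduction to a bound on principal minors

Let $M_L$ be the perturbed matrix and $A_L=M_L-\delta V$. Thus $A_L=H_L$, except in the second part of Theorem 3. Put
$$U_L(E)=N^{-1}\log|\det(M_L-E)|.$$

**Lemma 6.** *For every $E$ and every sequence $\delta\to0$,*
$$\limsup N^{-1}\log W_\delta(H_L-E)\le\Phi(E).$$
*Moreover, $\mathbb P(U_L(E)>c)\to0$ for every $c>\Phi(E)$.*

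*Proof.* Fix $u\in C^1$, and let $\phi(x)=Lu(x/L)$ and $B=(H_L-E)^\phi$. Up to $o(1)$, the entries of $B$ are those given by the symbol
$$b(x,z)=a(x,e^{\nabla u(x)}z)-E.$$
Freeze the coefficients along closed paths of fixed length. This shows that $N^{-1}\operatorname{tr}(BB^*)^k$ converges to the mean of $n^{-1}\operatorname{tr}(bb^*)^k$ over $\Omega\times\mathbb T^d$.

By polynomial approximation, for fixed $\tau>0$ the quantity $N^{-1}F_\tau(H_L-E,\phi)$ converges to the mean of $\frac1{2n}\log\det(\tau^2+bb^*)$. As $\tau\downarrow0$, this mean decreases to the functional in (2). Lemma 4 and monotonicity in $\tau$ give the first claim.

Let $Y=(M_L-H_L)^\phi$. Apply Cauchy–Binet and Cauchy–Schwarz to $B+Y=(B,\ \tau I)\binom{I}{Y/\tau}$ to get
$$\log|\det(B+Y)|\le F_\tau(H_L-E,\phi)+\tfrac12\log\det(1+Y^*Y/\tau^2).$$
The matrix $Y$ is banded and $\mathbb E|Y_{ij}|^\kappa\to0$ uniformly. By Hadamard's inequality, the last term has mean $o(N)$. ∎

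**Proposition 7.** *Suppose that every subsequence of $L$ has a further subsequence along which, for almost every $E$, almost surely*
$$\liminf N^{-1}\log W_\delta(A_L-E)\ge\Phi(E). \tag{5}$$
*Then $\nu_L\to\nu$.*

*Proof.* Fix $E$, and write $A=A_L-E$ and $M=A+\delta V$. Expanding the principal minors of $A=M-\delta V$ gives
$$W_\delta(A)\le\sum_T\delta^{|T|}|\det M_{T^c}|\prod_{j\in T}(1+|\xi_j|)\le W_{t\delta}(M)\prod_j\max\Big(1,\frac{1+|\xi_j|}{t}\Big).$$
The logarithm of the last product has mean $o(N)$, since $t\to\infty$.

Let $\theta=2\log t/(t+\log t)$, which tends to $0$. Hölder's and Hadamard's inequalities give
$$W_{t\delta}(M)\le W_{\delta/t}(M)^{1-\theta}W_1(M)^\theta,\qquad 1\le W_1(M)\le\prod_j\big(1+\|\text{row}_jM\|_2\big).$$
In particular $\mathbb E\log W_1(M)\le CN$.

By (1), all principal minors of $M$ are almost surely nonzero. For $T=\{j_1,\dots,j_k\}$, remove one index at a time using Schur complements. This gives
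$$\frac{\delta^{k}|\det M_{T^c}|}{|\det M|}=\prod_{i=1}^k|\xi_{j_i}-w_i|^{-1},$$
where $w_i$ does not depend on $\xi_{j_1},\dots,\xi_{j_i}$. Integrating $\xi_{j_1},\xi_{j_2},\dots$ in this order bounds the $\kappa$-th moment by $C^k$. As $\kappa\le1$,
$$\mathbb E\Big(\frac{W_{\delta/t}(M)}{|\det M|}\Big)^\kappa\le(1+Ct^{-\kappa})^N=e^{o(N)}.$$
These estimates and Markov's inequality yield
$$N^{-1}\log W_\delta(A)\le(1-\theta)U_L(E)+o_{\mathbb P}(1).$$
With (5) and Lemma 6, it follows that along the subsequence $U_L(E)\to\Phi(E)$ in probability for almost every $E$. For the moment the value $-\infty$ is allowed.

Weyl's and Hadamard's inequalities give
$$\int\log(1+|\lambda|^2)\,d\nu_L(\lambda)\le N^{-1}\sum_j\log\big(1+\|\text{row}_jM_L\|_2^2\big).$$
The right side is bounded in $L^2(\mathbb P)$. So the $\nu_L$ are tight in probability, and $U_L$ is bounded in $L^2(\mathbb P\otimes dE)$ on each disc. Hence $\Phi$ is locally integrable and $U_L\to\Phi$ in $L^1(\mathbb P\otimes dE)$ on each disc. Since $\Delta U_L=2\pi\nu_L$, the claim follows. ∎

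## 4. Freezing and smoothing

By Lemma 4, to prove (5) for $A=H_L-E$ it suffices to bound $F(A,\phi)$ from below, uniformly in $\phi$. We may assume that
$$F(A,\phi)\le F(A,0)\le CN. \tag{6}$$

### A frozen cube

**Lemma 8.** *Let $Q$ be a lattice cube of side $\ell>2r$. Let $B_Q$ be the Toeplitz matrix on $Q$ with symbol $a(x_0,\cdot)-E$. For all $p\in\mathbb R^d$ and all real $\psi$ on $Q\times\{1,\dots,n\}$,*
$$F(B_Q,\psi)\ge\ell^dR_E(x_0,p)-C\ell^{d-1}\big(t+|p|+\operatorname{osc}_Q(\psi-p\cdot x)\big).$$

*Proof.* Let $C_\theta$ be the block circulant on $Q\cong(\mathbb Z/\ell)^d$ with symbol $a(x_0,e^{p+i\theta}z)-E$. Fourier diagonalization shows that the mean of $\log|\det C_\theta|$ over $\theta$ is exactly $\ell^dR_E(x_0,p)$. Choose $\theta$ for which it is at least this mean.

Let $S$ be the set of indices within distance $r$ of the complement of $Q$, so $|S|\le C\ell^{d-1}$. Up to conjugation by a diagonal unitary matrix, the other rows of $C_\theta$ are rows of $B_Q^{p\cdot x}$.

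Expand $\det C_\theta$ along the rows $S$. The sum $\sum_T|\det(C_\theta)_{S,T}|$ is at most the product of the $\ell^1$ norms of these rows, hence at most $e^{C(1+|p|)|S|}$. Thus some $T$ with $|T|=|S|$ satisfies
$$\log\big|\det(B_Q^{p\cdot x})_{S^c,T^c}\big|\ge\ell^dR_E(x_0,p)-C(1+|p|)|S|.$$
Replacing $p\cdot x$ by $\psi$ changes the left side by at most $|S|\operatorname{osc}_Q(\psi-p\cdot x)$. Now keep this single term of (4). ∎

### An a priori gradient bound

Let $\Lambda^{(s)}$ be the set of $x$ such that all lattice points within distance $s$ of $x$ belong to $\Lambda$. Since $\Omega$ is Lipschitz,
$$|\Lambda\setminus\Lambda^{(s)}|\le CsN/L\qquad(s\ge1). \tag{7}$$

Extend $\phi$ by zero and write $\phi(x,\alpha)=f(x)+g(x,\alpha)$, where $f=\phi(\cdot,1)$. For lattice functions, $\nabla$ denotes the vector of forward differences.

Suppose that the symbol is constant and irreducible, or is as in Theorem 2. Then any two indices over equal or neighbouring sites are joined by a directed path of bounded length, along which the matrix entries are bounded away from zero. On each edge $(i,j)$ of such a path,
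$$\phi(j)-\phi(i)\le\log^+|A^\phi(i,j)|+C.$$
So (6) and Lemma 5(3) give, for a fixed $s_0$,
$$\sum_{x\in\Lambda^{(s_0)}}\Big(|\nabla f(x)|+\max_\alpha|g(x,\alpha)|\Big)\le CtN. \tag{8}$$

### The tiling at scales $(\ell,m)$

Let $\ell>2r$ and $m\ge4\ell$ be integers. Tile $\mathbb Z^d$ by cubes $\widehat Q$ of side $\ell+2r$, and keep those that meet $\Lambda^{(10m)}$. They lie in $\Lambda^{(9m)}$. Let $Q\subset\widehat Q$ be the concentric cube of side $\ell$, and choose a point $c_Q\in Q$.

For $|y|\le2m$ put
$$\Sigma_y=\Lambda\setminus\bigcup_Q(\widehat Q+y)\subset\Lambda\setminus\Lambda^{(12m)}.$$
The matrix $A$ has no nonzero entries between any two of the sets $Q+y$ and $\Sigma_y$. Together these sets omit at most $CN/\ell$ indices. Also $|\Sigma_y|\le CmN/L$ by (7).

The symmetric probability weight $w_m(y)=\prod_im^{-2}(m-|y_i|)_+$ satisfies $w_m\le m^{-d}$ and $|\nabla w_m|\le Cm^{-d-1}$. For a lattice function $h$, put
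$$p_Q=\nabla(h*w_m)(c_Q),\qquad b_Q=m^{-d}\sum_{|x-c_Q|\le2m}|\nabla h(x)|.$$
The bounds on $w_m$ give
$$|p_Q|\le b_Q,\qquad |\nabla(h*w_m)(x)-p_Q|\le Cb_Q\ell/m\quad\text{for }|x-c_Q|\le3\ell, \tag{9}$$
$$\sum_Q\ell^db_Q\le C\sum_{\Lambda^{(5m)}}|\nabla h|. \tag{10}$$

## 5. Proof of Theorem 1

### The basic inequality

Assume first that the symbol is irreducible, and write $R=R_E$. Discard finitely many $E$. Then (3) gives $\inf R>-\infty$, and in case (b) it gives $R(p)\ge c|p|-C$ with $c>0$.

We use scales $(\ell_j,m_j)$ for $1\le j\le J$, chosen below independently of $E$ and $\phi$. They satisfy $m_1\to\infty$, $m_j=2m_{j-1}$ and $m_J=o(L)$. Put $m_0=m_1/2$, $f_0=f$, and
$$\pi_j=w_{m_1}*\dots*w_{m_j},\qquad f_j=f*\pi_j,\qquad G_j=N^{-1}\sum_{\Lambda^{(10m_j)}}|\nabla f_j|.$$
The weight $\pi_j$ is supported in $|y|\le2m_j$ and is bounded by $m_j^{-d}$. By (8), $G_0\le Ct$.

Using the tiling at level $j$, define
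$$\chi_j(E)=N^{-1}\sum_y\pi_j(y)\log^-\big|\det(H_L-E)_{\Sigma_y}\big|,$$
where $\log^-=\max(0,-\log)$. Factor each determinant into linear factors and use $\int_{\mathbb C}\log^-|E|\,dE=\pi/2$. This gives
$$\int_{\mathbb C}\sum_j\chi_j(E)\,dE\le Cm_J/L\to0.$$
So every subsequence has a further subsequence along which $\sum_j\chi_j(E)\to0$ for almost every $E$. Fix such an $E$. This choice does not depend on $\phi$.

Apply Lemma 5(2) to the sets $Q+y$ and $\Sigma_y$, and average over $y$ with weight $\pi_j$. All the matrices $A_{Q+y}$ are copies of $B_Q$. Lemma 5(1) therefore gives
$$F(A,\phi)\ge\sum_QF(B_Q,\phi*\pi_j)-N\chi_j(E)-CtN/\ell_j.$$
Use (9) with $h=f_{j-1}$. Then
$$\operatorname{osc}_Q(\phi*\pi_j-p_Q\cdot x)\le Cb_Q\ell_j^2/m_j+2\sup_Q|g*\pi_j|.$$
The bounds on $\pi_j$ and (8) give $\sum_Q\ell_j^d\sup_Q|g*\pi_j|\le CtN$. Now Lemma 8 and (10) yield
$$\frac{F(A,\phi)}N\ge\frac1N\sum_Q\ell_j^dR(p_Q)-\chi_j(E)-C\Big[\frac t{\ell_j}+\Big(\frac1{\ell_j}+\frac{\ell_j}{m_j}\Big)G_{j-1}\Big]. \tag{11}$$
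The constant $C$ does not depend on the scales.

If $\ell_J\to\infty$, then $\sum_Q\ell_J^d=(1-o(1))|\Lambda|$. So at $j=J$ the first term on the right is at least $\frac1n\inf R-o(1)$. To prove (5), it remains to make the bracket tend to zero at $j=J$.

### Case (c)

Choose integers $K\to\infty$ with $Kt=o(\sqrt L)$. Take $J=1$, $\ell_1=K\lceil t\rceil$ and $m_1=\ell_1^2$. The bracket is then $O(1/K)$.

### Case (b)

Choose integers $K\to\infty$ with $K^2t=o(L)$. Take
$$\ell_j=K2^j,\qquad m_j=K\ell_j,\qquad J=\lceil\log_2t\rceil.$$
By (9) and (10),
$$G_j\le CN^{-1}\sum_Q\ell_j^d|p_Q|+CG_{j-1}/K.$$
Bound the sum using (6), (11) and $R(p)\ge c|p|-C$. For large $L$ we obtain
$$G_j\le C(1+t2^{-j})+\tfrac14G_{j-1}\qquad(1\le j\le J).$$
Since $G_0\le Ct$, induction gives $G_j\le C'(1+t2^{-j})$. In particular $G_{J-1}\le3C'$, so the bracket at $j=J$ is $O(1/K)$.

In both cases, the proof of the lower bound used no property of $\Lambda$ other than (7).

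### Case (a)

Let $\mathcal S=\{k\ne0:a_k\ne0\}$. Let $\mathcal S_0$ consist of those $k\in\mathcal S$ that occur in some finite sum of elements of $\mathcal S$ equal to zero. The semigroup generated by $\mathcal S_0\cup\{0\}$ is a lattice $\Gamma\cong\mathbb Z^{d'}$.

Let $a^0$ be the part of $a$ supported on $\mathcal S_0\cup\{0\}$. A nontrivial cycle in the permutation expansion of a principal minor uses only steps from $\mathcal S_0$. Hence $a$ and $a^0$ give the same $W_\delta$.

The set $\mathcal S_0$ is the intersection of $\mathcal S$ with the largest linear subspace of the rational cone generated by $\mathcal S$. That subspace is an exposed face of the cone. So there is $q$ with $q\cdot k=0$ on $\mathcal S_0$ and $q\cdot k<0$ on $\mathcal S\setminus\mathcal S_0$. Replace $p$ by $p+sq$ and let $s\to\infty$. Fatou's lemma gives
$$\inf R^{a}_E\le\inf R_E^{a^0}.$$
It therefore suffices to prove (5) for $a^0$. This is trivial if $d'=0$.

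If $d'\ge1$, a basis of $\Gamma$ turns $a^0$ into an irreducible nondegenerate symbol in $d'$ variables, with the same Ronkin infimum. The matrix is a direct sum over the cosets of $\Gamma$. Identify the slices of $\Lambda$ by these cosets with subsets of $\mathbb Z^{d'}$, and place them far apart. Their union satisfies (7), so the lower bound of case (b) applies.

Proposition 7 now proves convergence in all three cases.

### Sharpness

On $\Omega=(0,1)^2$ take
$$a=z_1(1+\varepsilon s)+z_1^{-1}(1-\varepsilon s),\qquad s=z_2+z_2^{-1},\qquad 0<\varepsilon<\tfrac14.$$
Diagonalize the Hermitian Toeplitz matrix of $s$ unitarily. Then $H_L$ splits into tridiagonal blocks with off-diagonal entries $1\pm\varepsilon\lambda$, where $|\lambda|\le2$. So $H_L$ is similar to a Hermitian matrix, with condition number at most $e^{C\varepsilon L}$.

Choose $\varepsilon$ with $C\varepsilon<c$. By (1), $\|V\|$ is polynomially bounded with probability tending to one. On that event, the Bauer–Fike theorem puts every eigenvalue of $H_L+e^{-cL}V$ within $o(1)$ of $\mathbb R$.

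On the other hand, $a$ is invariant under $z_2\mapsto z_2^{-1}$ and under $(z_1,z_2)\mapsto(z_1^{-1},-z_2)$. So $R_E$ is even and convex, and its minimum is at $0$. Thus $\nu$ is the push-forward of Haar measure by $a$. Since $\operatorname{Im}a=4\varepsilon\sin\theta_1\cos\theta_2$ on the torus, $\nu(\mathbb R)=0$. Hence $\nu_L\not\to\nu$. ∎

## 6. Proof of Theorem 2

Fix $E$, write $R=R_E$, and put $\sigma(p)=\max_{k\in\mathcal K}k\cdot p$. The hypotheses and (3) give
$$\sigma(p)\ge c|p|,\qquad |R(x,p)-\sigma(p)|\le C. \tag{12}$$
By convexity, $R$ is uniformly Lipschitz in $p$. Mahler measure is continuous in the coefficients of polynomials of bounded degree [Bo], so $R$ is jointly continuous. Using (12) for large $p$, we obtain a modulus of continuity $\omega$ with
$$|R(x,p)-R(x',p')|\le\omega(|x-x'|)(1+|p|)+C|p-p'|. \tag{13}$$
By mollification, Lipschitz functions $u$ may then be used in (2).

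Let $\alpha$ be the Hölder exponent. In Steps 1–3 we prove (5) for $\delta=L^{-\alpha/8}$. Put $\tau=\delta^2$. Let $\phi$ satisfy (6), and use the tiling with
$$\ell=\lceil\log^2L\rceil,\qquad m=\ell^3,\qquad h=\phi.$$
Deleting $\Sigma_y$ and the corridors in Lemma 5(2) gives
$$F(A,\phi)\ge\sum_Q\sum_yw_m(y)F(A_{Q+y},\phi)-o(N). \tag{14}$$

**Step 1: freezing.** Fix a large number $K$. Put $\mu_Q=p_Q$ if $|p_Q|\le K$, and $\mu_Q=Kp_Q/|p_Q|$ otherwise. Let $B_Q$ be frozen at $c_Q/L$. After identifying $Q+y$ with $Q$,
$$\|A_{Q+y}-B_Q\|\le C(m/L)^\alpha.$$

For any matrix $B$, differentiating (4) gives
$$\partial_{\psi(j)}F(B,\psi)=\tau^2\big[(\tau^2+ZZ^*)^{-1}-(\tau^2+Z^*Z)^{-1}\big]_{jj},\qquad Z=B^\psi.$$
These derivatives lie in $[-1,1]$ and sum to zero. Let $\rho_Q$ be the gradient of $F(B_Q,\cdot)$ at $\mu_Q\cdot x$.

At this point, replacing $B_Q$ by $A_{Q+y}$ changes the value of $F$, and its gradient in $\ell^1$ norm, by at most
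$$\eta=C_K\ell^d\tau^{-2}(m/L)^\alpha=O(L^{-\alpha/3}).$$
This follows from the resolvent identity. With $\psi_y=\phi(\cdot+y)-\mu_Q\cdot x$, convexity gives
$$F(A_{Q+y},\phi)\ge F(B_Q,\mu_Q\cdot x)+\langle\rho_Q,\psi_y\rangle-\eta(1+\operatorname{osc}_Q\psi_y).$$
By (8), the last terms sum over $Q$ to $O(\eta tN)=o(N)$.

By (9), the average of $\langle\rho_Q,\psi_y\rangle$ over $y$ is
$$\langle\rho_Q,(p_Q-\mu_Q)\cdot x\rangle+O(\ell^db_Q\ell^2/m).$$
By (8) and (10), these errors sum to $O(tN/\ell)=o(N)$. In terms of the convex function $e_Q(\mu)=\ell^{-d}F(B_Q,\mu\cdot x)$, inequality (14) becomes
$$F(A,\phi)\ge\sum_Q\ell^d\big[e_Q(\mu_Q)+\nabla e_Q(\mu_Q)\cdot(p_Q-\mu_Q)\big]-o(N). \tag{15}$$

**Step 2: removing the truncation.** Lemma 8 gives $e_Q(\mu)\ge R(c_Q/L,\mu)-o(1)$, uniformly for $|\mu|\le K$. This bounds the bracket in (15) when $|p_Q|\le K$.

Otherwise $p_Q=\lambda\mu_Q$ with $\lambda=|p_Q|/K>1$. By convexity, (12) and $e_Q(0)\le C$, the bracket is at least
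$$\lambda e_Q(\mu_Q)-(\lambda-1)e_Q(0)\ge\sigma(p_Q)-C\lambda\ge R(c_Q/L,p_Q)-C'|p_Q|/K.$$
For large $L$ these constants do not depend on $K$.

If $K$ is large, (6), (12) and (15) now imply $\sum_Q\ell^d|p_Q|\le CN$. Therefore
$$F(A,\phi)\ge\sum_Q\ell^dR(c_Q/L,p_Q)-CN/K-o(N). \tag{16}$$

**Step 3: integration over position.** Interpolate $\phi*w_m$ multilinearly and put $v(x)=L^{-1}(\phi*w_m)(Lx)$. Let $\Omega_L$ be the union of the sets $L^{-1}(\widehat Q+[0,1)^d)$. For large $L$ it lies in $\Omega$, by the exterior cone condition, and it contains any given compact subset of $\Omega$. By (8)–(10), (13) and Step 2,
$$\int_{\Omega_L}|\nabla v|\le C,\qquad\int_{\Omega_L}R(x,\nabla v)\,dx=L^{-d}\sum_Q\ell^dR(c_Q/L,p_Q)+o(1). \tag{17}$$

A Lipschitz domain admits a smooth compactly supported vector field $\zeta$ that points uniformly inward along its boundary. For small $\varepsilon$, the diffeomorphism $\Theta=\mathrm{id}+\varepsilon\zeta$ maps $\overline\Omega$ into $\Omega$, and hence into $\Omega_L$ for large $L$.

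Use $u=v\circ\Theta$ in (2) and change variables. From (13), $R\ge-C$ and $|\Omega\setminus\Theta\Omega|\le C\varepsilon$, we get
$$|\Omega|\Phi(E)\le\int_{\Omega_L}R(x,\nabla v)\,dx+C\big(\varepsilon+\omega(C\varepsilon)\big).$$
Combine this with (16) and (17). All errors are uniform in $\phi$. Letting $L\to\infty$, then $\varepsilon\to0$ and $K\to\infty$, proves (5) for $\delta=L^{-\alpha/8}$.

**Step 4: all polynomial noise levels.** The function
$$\gamma\mapsto N^{-1}\log W_{L^{-\gamma}}(A)$$
is convex and nonincreasing. At $\gamma=\alpha/8$ its lower limit is at least $\Phi(E)$. At $\gamma=\alpha/16$ its upper limit is at most $\Phi(E)$, by Lemma 6. Since $\Phi(E)$ is finite, convexity gives the lower bound at every fixed $\gamma>\alpha/8$. Monotonicity then gives (5) whenever $t=O(\log L)$. Apply Proposition 7. ∎

**Example: averaging fails for $d=2$.** Let $\Omega$ be the unit disc and put
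$$b(z)=z_1+z_1^{-1}+z_2+z_2^{-1},\qquad \beta(x)=(-x_2,x_1),\qquad a(x,z)=b(e^{\beta(x)}z).$$
All frozen symbols have the same amoeba potential $\Phi_0$, namely that of $b$.

Since $b=(z_1+z_2)(1+z_1^{-1}z_2^{-1})$, its Ronkin function at $E=0$ is $\max(|p_1|,|p_2|)$. Hence $\Phi_0(0)=0$. The field $\beta$ is divergence-free and tangent to the boundary. So
$$\int_\Omega(\beta+\nabla u)\cdot\beta=\int_\Omega\beta\cdot\beta>0\qquad\text{for every }u,$$
which forces $\Phi(0)>0$.

The argument for (13), applied to the variable $E$, shows that $\Phi$ and $\Phi_0$ are continuous. Their difference is nonnegative, and taking $u=0$ shows that it vanishes at infinity. It is therefore not harmonic. So $\nu$ differs from the common frozen law.

## 7. Proof of Theorem 3

Put $\Phi_x(E)=\inf_pR_E(x,p)$. We first check that
$$\Phi(E)=\int_0^1\Phi_x(E)\,dx. \tag{18}$$
The inequality $\ge$ is clear. For the converse, the infimum over $p$ may be taken over the rationals. By monotone convergence, the right side is approached by $\int R_E(x,p(x))\,dx$ with $p$ measurable and finitely valued. Approximate such a $p$ boundedly and almost everywhere by continuous functions $u'$. Upper semicontinuity of $R_E$ and Fatou's lemma give (18).

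We use the following classical facts [BG]. Fix $x$. For $E$ outside the Schmidt–Spitzer set, which has zero area, there is $p$ such that $a(x,e^pz)-E$ has no zero on the unit circle and has winding number zero. The large Toeplitz sections of this symbol have uniformly bounded inverses, and their normalized log-determinants converge to $R_E(x,p)$. The winding number equals $\partial_pR_E(x,p)$, so this limit is $\Phi_x(E)$.

For a matrix $B$ of size $\ell$, write $U_B(E)=\ell^{-1}\log|\det(B-E)|$. Suppose that $B_j$ have bandwidth $r$, sizes tending to infinity, and entries uniformly within $o(1)$ of those of the Toeplitz matrix of $a(x,\cdot)$. After conjugation by the weight $p\cdot x$, the difference is still $o(1)$ in norm. The bound on the inverses then gives $U_{B_j}\to\Phi_x$ almost everywhere.

This convergence also holds in $L^1_{\rm loc}$, because the $U_{B_j}$ are bounded in $L^2_{\rm loc}$. In particular $\Delta\Phi_x=2\pi\nu_x$. Applying it to large Toeplitz matrices frozen at points $x_j\to x$ shows that $x\mapsto\Phi_x$ is continuous in $L^1_{\rm loc}$.

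Fix a disc $\mathcal D$ and $\eta>0$. By compactness of $[0,1]$, there are $\varepsilon>0$ and $\ell_0$ such that, for every $x$,
$$\|U_B-\Phi_x\|_{L^1(\mathcal D)}\le\eta \tag{19}$$
whenever $B$ has bandwidth $r$, size at least $\ell_0$, and entries within $\varepsilon$ of the Toeplitz matrix of $a(x,\cdot)$.

Divide $[0,1]$ into finitely many intervals. Choose them so that on each one, every $a_k$ varies by less than $\varepsilon/3$ and $\Phi_x$ varies by less than $\eta$ in $L^1(\mathcal D)$. Form a set $S$ of deleted indices as follows:

1. Delete $r$ consecutive indices at each division point.
2. Delete $r$ consecutive indices starting at each row in which $\delta X$ has an entry of modulus above $\varepsilon/3$.
3. Delete every remaining run of length less than $\ell_0$.

Markov's inequality gives $\mathbb E|S|\le C_{\eta,\mathcal D}(1+\delta^\kappa L)$. Since $t=o(L)$ and $t\delta^\kappa\to0$, we have $t\,\mathbb E|S|=o(N)$.

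The remaining runs $I$ do not interact, and for large $L$ each satisfies the hypothesis of (19). Keeping the term $S$ in $W_\delta$ gives
$$N^{-1}\log W_\delta(A_L-E)\ge\sum_I\frac{|I|}NU_{(A_L)_I}(E)-\frac{t|S|}N.$$
By (18) and (19), the right side is within $2\eta+o_{\mathbb P}(1)$ of $\Phi$ in $L^1(\mathcal D)$.

As $\eta$ is arbitrary, the negative part of $N^{-1}\log W_\delta(A_L-E)-\Phi(E)$ tends to zero in $\mathbb P\otimes dE$-measure on every disc. Passing to subsequences gives (5). Proposition 7 and (18) finish the proof. ∎
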